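\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\sX}{\mathsf X}
\newcommand{\sH}{\mathsf H}
\newcommand{\sh}{\mathsf h}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\rank}{rank}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\title{The Schr\"odinger bootstrap for fundamental fields:\\
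free theories and the unitary Fermi gas\\ from positivity and crossing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We use positivity and crossing to determine correlation functions of fundamental fields, with any number of insertions, in Galilean and scale-invariant theories. No Lagrangian is assumed. The dynamical input is a gap in the neutral channel: separated groups of fields exchange only the identity through second order in time. We show that this order is optimal. In spatial dimensions $d=2$ and $d\ge4$, every unitary bosonic or fermionic solution is free. In $d=3$, the four-point function lies in an explicit convex set, parametrized by the weights of the shadow pair $\Delta=2,3$. At its extreme points, every bosonic solution is free. A single primary of dimension two determines exactly one fermionic solution, a unitary Fermi gas. For at most three fields, this is the only interacting extremal solution. The step from four-point functions to all correlators rests on the bound $\Delta\ge N$ at charge $N$ and an induction on the charge, which together exclude all $N$-body resonances. For stochastic responses we replace unitarity by nonnegativity and the Markov property. All responses are then free for $d\ge2$, and in one dimension they are determined by one idempotent matrix.
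\end{abstract}

\section{Introduction}
One explanation of universality is that few scale-invariant theories are consistent. For relativistic fixed points, the conformal bootstrap makes this idea quantitative by imposing unitarity and crossing on correlation functions \cite{PRV}. Fixed points with Galilean symmetry and dynamical exponent $z=2$ govern cold fermionic atoms at a Feshbach resonance \cite{MSW,NS} and the vacuum responses of diffusion-limited reactions \cite{LC,Shimada}. Their spacetime symmetry is usually the Schr\"odinger group \cite{Henkel}. It is natural to ask whether positivity and crossing determine these theories too. We address this question for fundamental fields, those of dimension $d/2$ in $d$ spatial dimensions.

Many ingredients of a Schr\"odinger bootstrap are available. They include constraints from null descendants \cite{GS}, convergence results for the operator product expansion (OPE) \cite{GKP,Pal}, and the representation theory of the neutral sector \cite{B1,B2}. Crossing has been verified in the Calogero model \cite{SS}. Our starting point is the work of Shimada \cite{Shimada}, who constructed the charge-two blocks in one dimension, obtained a sum rule from the identity, and fixed a mixing coefficient by nonnegativity. That work names the determination of the block weights as a central goal, and suggests that they obey a hierarchy of moment inequalities.

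Two-body scattering indicates what the answer should be. A scale-invariant point interaction of two bosons or fermions exists in $d=1$ and $d=3$, but not in $d=2$ or $d\ge4$ \cite{AGHH,NT}. This does not settle the question, for two reasons. First, the states created by the fields need not be closed under time evolution, so a wave equation for them cannot be assumed. Second, two-body data need not determine the theory. For certain unequal masses, a three-body resonance gives a second fixed point with the same four-point function \cite{NST,CDFMT}, and such a choice could arise at any particle number. In the analysis of the equal-mass gas by Werner and Castin \cite{WC}, the absence of $N$-body resonances is an assumption. The rigorous results of Moser and Seiringer \cite{MS1,MS2} give lower boundedness of the energy for $N+1$ and $2+2$ fermions.

We assume unitarity, Galilean and scale invariance, and one crossing condition: between separated groups of fields, only the identity is exchanged through order $t^2$. We prove that all correlators are then free for $d=2$ and $d\ge4$. For $d=3$, the four-point function depends on a single matrix $0\le P\le1$, the weight of the charge-two primaries of dimension two. For two fermionic fields $P$ is a number. At $P=0$ all correlators are free, and at $P=1$ all correlators are those of the unitary Fermi gas. Thus the gas is the unique solution that saturates a bound on an OPE coefficient. We also exclude interacting extremal solutions for any number of bosonic fields, including those for which no three-body Efimov effect occurs.

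The proof has three steps. Neutral-channel coefficients are moments of the positive measure in the charged channel. Fixing two moments makes a variance vanish, and this yields the Schr\"odinger equation at separated points. Positivity and scaling then fix the behavior at a pair collision. Finally, we show that collisions of three or more particles leave no freedom. For fermions in $d=3$, this uses a lower bound on scaling dimensions at every charge, which we derive with Lieb's spin reflection positivity \cite{Lieb}.

Section~\ref{sec:setting} gives the assumptions and the classification. Section~\ref{sec:moments} relates crossing to moments, and Section~\ref{sec:four} determines the four-point function and the free solutions. Sections~\ref{sec:contact} and~\ref{sec:unique} treat three dimensions. Section~\ref{sec:stochastic} treats stochastic responses, and Section~\ref{sec:discussion} describes what remains open. The appendices contain two estimates used in three dimensions.

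\section{Setting and assumptions}\label{sec:setting}
\subsection{The charged and neutral channels}
Consider $n$ fields $\Psi_a$ of unit mass and dimension $d/2$, all bosonic (upper signs) or all fermionic (lower signs). The index $a$ labels a basis of $V=\C^n$ and may include spin. Write $V_+=\operatorname{Sym}^2V$ and $V_-=\Lambda^2V$, and let $\cF_N$ be the symmetric or antisymmetric subspace of $L^2(\R^{dN};V^{\otimes N})$. We use the word ``symmetrization'' for either statistics.

A \emph{collision} is a configuration $\bx=(x_1,\dots,x_N)$ in which two positions agree. It is a \emph{triple collision} if at least three agree. A \emph{separated test function} is a smooth, compactly supported $f\in\cF_N$ that vanishes near all collisions. For such $f$, put
\begin{equation}
\begin{gathered}
Jf=\frac1{\sqrt{N!}}\int d\bx\,f_{a_1\dots a_N}(\bx)\,
\overline\Psi_{a_1}(0,x_1)\cdots\overline\Psi_{a_N}(0,x_N)|0\rangle,\\
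W_f(t)=\ip{Jf}{e^{-tH}Jf}=\ip f{K_N(t)f}.
\end{gathered}
\end{equation}
The kernel of $K_N(t)$ is the $2N$-point function with $N$ creations at time zero and $N$ annihilations at Euclidean time $t$.

We say that $f\in\cF_N$ is \emph{localized} in a compact set $Y\subset\R^d$ if it vanishes outside $Y^N$. The product $f\cdot g$ is the symmetrization of $f\otimes g$, normalized so that $\|f\cdot g\|=\|f\|\|g\|$ when $f$ and $g$ are localized in disjoint sets. The state $J(f\cdot g)$ is created by both groups of fields together. We assume the following.
\begin{enumerate}
\item[(A1)] The states of charge $N$ form a Hilbert space. It carries a continuous unitary representation of spacetime translations, Galilean boosts with mass $N$, and $z=2$ dilatations, with $H\ge0$. The map $J$ intertwines spatial translations, boosts, and dilatations with their usual actions on $\cF_N$.
\item[(A2)] The null descendant vanishes: $HJf=J(-\frac12\nabla^2f)$ for one-particle test functions $f$.
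\item[(A3)] At equal times, correlators are given by the identity contribution: $\|Jf\|=\|f\|$. Thus $J$ extends to an isometry on $\cF_N$.
\item[(A4)] If $f$ and $g$ are localized in disjoint compact sets and $Jf,Jg\in\Dom H$, then
\begin{equation}\label{eq:gap}
\boxed{W_{f\cdot g}(t)=W_f(t)\,W_g(t)+o(t^2),\qquad t\to0^+.}
\end{equation}
\end{enumerate}
We do not assume that $J$ is onto, or that the spectrum of primaries is discrete. We also do not use rotations or special conformal transformations.

Equation~\eqref{eq:gap} is our crossing condition. Its left side has a positive decomposition into charged states. Its right side is the identity contribution in the neutral channel, in which each group is fused with its conjugate. An exchange that decays as $L^{-\delta}$ with the distance between the groups has relative size $(t/L^2)^{\delta/2}$. Hence (A4) excludes exchanges with $0<\delta\le4$, such as the inverse-square force of the Calogero model. When the neutral operators other than the identity annihilate the vacuum, as in theories without massless states \cite{B1,B2}, one expects \eqref{eq:gap} to all orders in $t$.

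\subsection{The classification}
A \emph{solution} is a sequence $(K_N)_{N\ge1}$ arising from (A1)--(A4). It is \emph{free} if $K_N(t)=e^{t\nabla^2/2}$ for all $N$. It is \emph{pure} if $K_2(t)$ is a semigroup. Since
\begin{equation}\label{eq:pure}
K_2(2t)-K_2(t)^2=J^*e^{-tH}(1-JJ^*)e^{-tH}J,
\end{equation}
purity means that $J\cF_2$ is invariant under time evolution. It is automatic when equal-time products of the fields span the Hilbert space.

\begin{theorem}\label{thm:main}
Let $d\ge2$.
\begin{enumerate}
\item[(i)] For $d=2$ and $d\ge4$, every solution is free.
\item[(ii)] For $d=3$, the four-point function is fixed through \eqref{eq:four} by a Hermitian matrix $P$ on $V_\pm$ with $0\le P\le1$. The scalar primaries of dimensions $2$ and $3$ have weights $P$ and $1-P$. A solution is pure if and only if $P$ is a projection, and free if and only if $P=0$.
\item[(iii)] For $d=3$, every pure bosonic solution is free. Every pure fermionic solution with $n\le3$ has $\rank P\le1$.
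\item[(iv)] For $d=3$, any $n$, and any rank-one projection $P$ on $V_-$, there is exactly one fermionic solution with weight $P$. It is the unitary Fermi gas $K_N(t)=e^{-tH_N}$, where $H_N$ is the closure of the operator $S_N$ of Section~\ref{sec:domain}. The primaries exchanged in $K_N$ satisfy $\Delta\ge N$.
\end{enumerate}
\end{theorem}

Projections are the extreme points of $\{0\le P\le1\}$, so purity is extremality of the four-point function. In the free case and in (iv), we prove the stronger statement $e^{-tH}J=Je^{-tH_N}$, with $H_N=-\frac12\nabla^2$ in the free case. Ordered correlators with creations at different times and annihilations at different later times then follow by composition.

\section{Crossing as a moment problem}\label{sec:moments}
\subsection{Neutral coefficients and Casimir moments}
We use one elementary fact. Let $w(t)=\int e^{-tE}d\sigma(E)$, with $\sigma$ a finite positive measure on $[0,\infty)$. Then
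\begin{equation}\label{eq:taylor}
w(t)=\text{polynomial}+o(t^k)\quad\Longleftrightarrow\quad\int E^k\,d\sigma<\infty,
\end{equation}
and in that case the coefficient of $t^j$ is $\int(-E)^jd\sigma/j!$ for $j\le k$. Indeed, the left side makes the finite difference $\int(1-e^{-tE})^kd\sigma$ of order $t^k$, so Fatou's lemma applies. The converse follows by dominated convergence.

At pairwise equal times, the block of a charge-two primary with $\Delta=d/2+1+\nu$ is the center-of-mass heat kernel times the radial kernel
\begin{equation}\label{eq:block}
e^{-th_\nu}(r,s)=\frac{\sqrt{rs}}{2t}\,e^{-(r^2+s^2)/4t}I_\nu\Bigl(\frac{rs}{2t}\Bigr),
\qquad h_\nu=-\partial_r^2+\frac{\nu^2-\frac14}{r^2},
\end{equation}
in its partial wave \cite{WC,SS,Shimada}. Here $\nu>-1$, and the Casimir eigenvalue is an affine function of $\nu^2$. Free fields have $\nu=\ell+d/2-1$ at angular momentum $\ell$.

Suppose that a partial wave is a superposition of blocks with a finite positive weight $\mu$. For $0\ne v\in C_c^\infty(0,\infty)$, put
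\[
w(t)=\int\ip v{e^{-th_\nu}v}\,d\mu(\nu),\qquad m_k=\int\nu^{2k}d\mu(\nu).
\]
The quantity $\ip v{h_\nu^kv}$ is a polynomial of degree $k$ in $\nu^2$, with leading coefficient $\|r^{-k}v\|^2>0$. By \eqref{eq:taylor}, the neutral expansion of $w$ exists through order $t^k$ exactly when $m_k<\infty$. Its coefficients are related to $m_0,\dots,m_k$ by an invertible triangular map. By the Stieltjes moment theorem \cite{Akhiezer}, a prescribed expansion of $w$ therefore comes from positive weights if and only if
\begin{equation}\label{eq:hankel}
(m_{i+j})_{i,j\ge0}\ge0,\qquad(m_{i+j+1})_{i,j\ge0}\ge0.
\end{equation}
This is an equal-time form of the hierarchy suggested in Ref.~\cite{Shimada}. The identity gives $m_0=1$, and the inequality $m_2\ge m_1^2$ is saturated only by a single Casimir eigenvalue.

\subsection{The order of the gap is optimal}
For $d\ge2$, choose a partial wave of $\cF_2$ with $\nu_0=\ell+d/2-1\ge2$. Double it, let $J$ act as $v\mapsto(v,v)/\sqrt2$, and evolve the two copies with $h_{\nu_\pm}$, where $\nu_\pm^2=\nu_0^2\pm1$. Leave all other partial waves and all other charges free. Then (A1)--(A3) hold.

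All three radial operators are essentially self-adjoint on $C_c^\infty(0,\infty)$, and $h_{\nu_0}$ is the average of the other two as a differential expression. Hence $Jf\in\Dom H$ implies that $f$ is in the free domain and has the free mean energy. Products of two disjointly localized one-particle functions in $H^2$ have $J(f\cdot g)\in\Dom H$. Thus \eqref{eq:gap} holds with $O(t^2)$ in place of $o(t^2)$. The four-point function contains two new primaries of spin $\ell$, so Theorem~\ref{thm:main} fails under this weaker condition.

\subsection{A Leibniz rule for the Hamiltonian}
The vanishing of the variance has a form valid at all charges. Call $f$ \emph{regular in} $Y$ if $Jf\in\Dom H$ and $HJf=J\dot f$, where both $f$ and $\dot f$ are localized in $Y$.

\begin{lemma}\label{lem:leibniz}
If $f$ and $g$ are regular in disjoint compact sets, then $f\cdot g$ is regular in their union, and
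\begin{equation}
\boxed{HJ(f\cdot g)=J(\dot f\cdot g+f\cdot\dot g).}
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:taylor}, every product covered by (A4) satisfies $J(f\cdot g)\in\Dom H$. Put $u=\dot f\cdot g+f\cdot\dot g$. The coefficient of $t^2$ in \eqref{eq:gap} gives
\[
\|HJ(f\cdot g)\|^2=\|\dot f\|^2\|g\|^2+2\ip f{\dot f}\ip g{\dot g}+\|f\|^2\|\dot g\|^2=\|u\|^2.
\]
Choose disjoint compact neighborhoods of the two sets, and let $f_1,g_1$ be localized in them with $Jf_1,Jg_1\in\Dom H$. Polarizing \eqref{eq:gap} in each argument and taking the coefficient of $t$ gives
\[
\ip{J(f_1\cdot g_1)}{HJ(f\cdot g)}=\ip{f_1\cdot g_1}u.
\]
By (A2) and the first sentence of the proof, $f_1$ and $g_1$ may be arbitrary products of disjointly supported one-particle test functions in these neighborhoods. The closed span of the $f_1\cdot g_1$ therefore contains $u$. Hence $\ip{Ju}{HJ(f\cdot g)}=\|u\|^2$, and $\|HJ(f\cdot g)-Ju\|^2=0$.
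\end{proof}

Every separated test function is a limit in $C_c^\infty$ of sums of such products. Since $H$ is closed, we obtain
\begin{equation}\label{eq:separated}
HJf=J(-\tfrac12\nabla^2f)\qquad\text{for all separated test functions }f.
\end{equation}
We will also use the following observation. Suppose that $HJ=JS$ on a domain where $S$ is essentially self-adjoint. Then $(H+i)^{-1}J=J(\overline S+i)^{-1}$ on the dense range of $S+i$, and likewise with $-i$. Consequently
\begin{equation}\label{eq:intertwine}
e^{-tH}J=Je^{-t\overline S}.
\end{equation}

\section{The four-point function and the free solutions}\label{sec:four}
\subsection{Positivity fixes the block weights}
Write $R=(x_1+x_2)/2$ and $r=x_1-x_2$. By Galilean invariance and the Stone--von Neumann theorem, the charge-two space factorizes as $L^2(\R^d)\otimes\mathcal H'$. In this factorization $J=1\otimes j$ and $H=-\frac14\nabla_R^2+H'$, with $H'\ge0$. Hence $K_2(t)=e^{t\nabla_R^2/4}\otimes K_{\rm rel}(t)$, where $K_{\rm rel}(t)=j^*e^{-tH'}j$.

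\begin{proposition}\label{prop:four}
For $d=2$ and $d\ge4$, $K_{\rm rel}(t)=e^{t\nabla_r^2}$. For $d=3$, the same holds in all partial waves with $\ell\ge1$. On $s$-wave functions multiplied by $|r|$,
\begin{equation}\label{eq:four}
\boxed{K_{\rm rel}(t)=P\,e^{-th_{-1/2}}+(1-P)\,e^{-th_{1/2}},\qquad0\le P\le1.}
\end{equation}
\end{proposition}
\begin{proof}
We argue as in the derivation of Krein's resolvent formula \cite{AGHH}. For $\kappa>0$, consider the self-adjoint operator
\[
D(\kappa)=j^*(H'+\kappa^2)^{-1}j-(-\nabla_r^2+\kappa^2)^{-1}.
\]
By \eqref{eq:separated}, it annihilates $(-\nabla_r^2+\kappa^2)f$ for every test function $f$ supported away from zero. Any $u$ in its range therefore solves $(-\nabla_r^2+\kappa^2)u=0$ away from zero, so $\widehat u(q)$ is a polynomial divided by $q^2+\kappa^2$. Square integrability forces this polynomial to vanish for $d\ge4$, which settles those dimensions, and to be constant for $d=2,3$.

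In the latter cases, let $G_\kappa$ be the Green function of $-\nabla^2_r+\kappa^2$. Exchange symmetry and scale invariance give
\[
D(\kappa)=\kappa^{2-d}\,|G_\kappa\rangle\langle G_\kappa|\otimes T,
\]
with $T$ a constant Hermitian matrix on $V_\pm$. Test the resolvent on a real radial $f\in C_c^\infty(\R^d\setminus\{0\})$ times a unit eigenvector of $T$ with eigenvalue $\tau$. By positivity, the continuation of $\ip{jf}{(H'+\kappa^2)^{-1}jf}$ to $\kappa=-ik$, with $k>0$, has nonnegative imaginary part.

For $d=2$, we have $G_{-ik}=\frac i4(J_0+iY_0)(k|r|)$, and the imaginary part is
\[
\tfrac14a^2-\tfrac\tau8\,ab,\qquad a=\int fJ_0(k|r|)\,dr,\quad b=\int fY_0(k|r|)\,dr.
\]
The numbers $a$ and $b$ can be chosen independently, so $\tau=0$.

For $d=3$, we have $G_{-ik}=e^{ik|r|}/(4\pi|r|)$. With $\tau=4\pi c$, the imaginary part is
\[
\frac{(1-c)a^2+cb^2}{4\pi k},\qquad a=\int f\frac{\sin k|r|}{|r|}\,dr,\quad b=\int f\frac{\cos k|r|}{|r|}\,dr.
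\]
Thus $P=T/4\pi$ satisfies $0\le P\le1$. The radial kernel of $D(\kappa)$ is $Pe^{-\kappa(r+s)}/\kappa$. This is $P$ times the difference of the Neumann and Dirichlet resolvents on the half-line, which proves \eqref{eq:four}.
\end{proof}

For $d=3$, the $s$-wave satisfies
\begin{equation}\label{eq:defect}
K_{\rm rel}(2t)-K_{\rm rel}(t)^2=P(1-P)\bigl(e^{-th_{-1/2}}-e^{-th_{1/2}}\bigr)^2.
\end{equation}
Hence a solution is pure exactly when $P^2=P$.

\subsection{A free four-point function forces a free solution}\label{sec:free}
Let $\varrho$ be the distance to a linear subspace of codimension $c$. Choose a smooth $0\le\chi\le1$, equal to one on $(-\infty,1]$ and to zero on $[2,\infty)$, and put $\chi_\eps=\chi(\log\varrho/\log\eps)$. Direct integration gives, as $\eps\to0$,
\begin{equation}\label{eq:cutoff}
\nabla\chi_\eps,\ \nabla^2\chi_\eps\to0\quad
\text{in $L^1_{\rm loc}$ if $c\ge2$, and in $L^2_{\rm loc}$ if $c\ge4$.}
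\end{equation}

Suppose that $d\ge2$ and $K_2$ is free. By \eqref{eq:pure}, all smooth compactly supported two-particle functions are regular. Lemma~\ref{lem:leibniz} then extends \eqref{eq:separated} to all test functions that vanish near triple collisions. Triple collisions form finitely many subspaces of codimension $2d\ge4$. Applying \eqref{eq:cutoff} to each in turn, and then symmetrizing, shows that these test functions form a core for $\nabla^2$, as is well known \cite{Svendsen}. By \eqref{eq:intertwine}, the solution is free. This proves parts (i) and (ii) of Theorem~\ref{thm:main}.

\section{Contact conditions and excluded solutions in three dimensions}\label{sec:contact}
\subsection{The contact domain}\label{sec:domain}
Let $d=3$, and let $P$ be a projection on $V_\pm$, extended by zero to $V\otimes V$. For a pair $p=\{i,j\}$, write $r_p=x_i-x_j$, and let $P_p$ act on the indices of that pair. Throughout, $\eta$ is a smooth radial cutoff equal to one near zero.

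The space $\cD_N$ consists of the compactly supported $\psi\in\cF_N$ that vanish near all triple collisions and satisfy the following Bethe--Peierls conditions. Near any other configuration, whose set of coincident pairs we call $\cC$, we require
\begin{equation}\label{eq:local}
\psi=\sum_{A\subset\cC}\varphi_A\prod_{p\in A}\frac1{|r_p|}
\end{equation}
with smooth $\varphi_A$. For $p\in A$, the function $\varphi_A$ is even in $r_p$ at fixed $x_i+x_j$, and $P_p\varphi_A=\varphi_A$. For $p\in\cC\setminus A$, we require $P_p\varphi_A=0$ at $r_p=0$.

Define $S_N\psi=-\frac12\nabla^2\psi$, computed away from collisions. Evenness gives $\nabla^2(\varphi/|r|)=O(1/|r|)$, so $S_N\psi\in L^2$. Multiplication by a smooth symmetric function of the positions preserves $\cD_N$, because such a function is even in each $r_p$.

For $N=2$, the generator of the semigroup $K_{\rm rel}$ is the usual point-interaction Hamiltonian \cite{AGHH}. Its domain consists of the functions $\varphi+\xi\eta/|r|$ with $\varphi\in H^2$, $P\xi=\xi$, and $P\varphi(0)=0$. Smooth compactly supported $\varphi$ give a core. Therefore $S_2$ is essentially self-adjoint and generates $K_2$.

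\begin{lemma}\label{lem:contact}
In a pure solution, $HJ\psi=JS_N\psi$ for all $\psi\in\cD_N$. In particular, $S_N\ge0$.
\end{lemma}
\begin{proof}
For $N=2$ this follows from \eqref{eq:pure}. For general $N$, use a symmetric partition of unity. We may then assume that $\psi$ is the symmetrization of one expression \eqref{eq:local}, in which each pair of $\cC$ and each remaining particle is confined to its own small ball.

Approximate each $\varphi_A$ in $C_c^\infty$ by sums of products of functions of these groups. In each pair factor, replace $\varphi$ by $\frac12P[\varphi(r)+\varphi(-r)]$ if $p\in A$, and by $\varphi-\eta(r)P\varphi|_{r=0}$ otherwise, with $\eta$ of small support. These operations are continuous, leave $\varphi_A$ unchanged, and restore the contact conditions. The approximants and their Laplacians converge in $L^2$. After symmetrization they are sums of products of regular functions, so Lemma~\ref{lem:leibniz} and the closedness of $H$ give the claim.
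\end{proof}

The contact conditions separate in hyperspherical coordinates \cite{WC}. Let $R$ be the center of mass and $\rho^2=\sum_i|x_i-R|^2$. Acting on $\rho^{(3N-4)/2}\psi$, we have
\begin{equation}\label{eq:radial}
S_N=-\frac{\nabla_R^2}{2N}+\frac12\Bigl(-\partial_\rho^2+\frac{\Omega_N-\frac14}{\rho^2}\Bigr),
\qquad\Omega_N=-\nabla^2_{S^{3N-4}}+\Bigl(\frac{3N-5}2\Bigr)^2.
\end{equation}
The domain $\cA_N$ of $\Omega_N$ consists of the functions $w$ on the sphere such that $u(R)v(\rho)w\in\cD_N$ for all $u\in C_c^\infty(\R^3)$ and $v\in C_c^\infty(0,\infty)$. Since $R$ and $\rho$ are symmetric functions, the restriction of any $\psi\in\cD_N$ to fixed $R$ and $\rho>0$ lies in $\cA_N$.

The operator $\Omega_N$ is the intrinsic Casimir, up to normalization and an additive constant. The constant $1/4$ in Hardy's inequality on the half-line is sharp, so $S_N\ge0$ requires $\Omega_N\ge0$.

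\subsection{The six-point function}
Let $c$ be the cyclic permutation of $V^{\otimes3}$, and define the exchange matrix
\[
\sX=P_{12}(c+c^{-1})P_{12}\qquad\text{on }\Ran P\otimes V.
\]

\begin{lemma}\label{lem:three}
If $\sX$ has an eigenvalue greater than $3\sqrt3/(2\pi)$, then $\Omega_3$ has a negative eigenvalue. If $-1\le\sX\le0$, then $\Omega_3\ge1$.
\end{lemma}
\begin{proof}
We use Efimov's separation of variables \cite{Efimov}. On the sphere $\rho=1$, put $x=(x_1-x_2)/\sqrt2$ and $y=(2x_3-x_1-x_2)/\sqrt6$, with $|x|=\sin\alpha$ and $|y|=\cos\alpha$. Let $\xi(\hat y)$ be a spherical harmonic of degree $\ell$ with values in $\Ran P\otimes V$, and let
\[
-u''+\frac{\ell(\ell+1)}{\cos^2\alpha}\,u=s^2u,\qquad u(\pi/2)=0,\quad u(0)=1.
\]
Let $g$ be the sum of $\xi(\hat y)u(\alpha)/(\sin\alpha\cos\alpha)$ and its two cyclic permutations. It solves $\Omega_3g=s^2g$ away from collisions. Splitting $u$ into even and odd parts at $\alpha=0$ shows that $g=\varphi_0+\varphi_1/|x|$ there. Both $\varphi_0$ and $\varphi_1$ are smooth, $\varphi_1$ is even in $x$, and $\varphi_1|_{x=0}=\xi$. At $x=0$, the two permuted terms have angle $\pi/3$ and direction $-\hat y$. Hence
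\begin{equation}\label{eq:regular}
P_{12}\varphi_0|_{x=0}=-M\xi,\qquad M=-u'(0)-(-1)^\ell\frac4{\sqrt3}\,u(\pi/3)\,\sX.
\end{equation}

For the first claim, take $\ell=0$, $s=i\sigma$, and $\sX\xi=\lambda\xi$. Then $u\propto\sinh\sigma(\pi/2-\alpha)$, and $M\xi=0$ becomes
\[
\sigma\cosh\frac{\pi\sigma}2=\frac{4\lambda}{\sqrt3}\sinh\frac{\pi\sigma}6.
\]
For $\lambda>3\sqrt3/(2\pi)$, comparison at small and large $\sigma$ gives a positive root. At this root, $g\in\cA_3$ and $\Omega_3g=-\sigma^2g$.

For the second claim, rotations of the positions preserve $\cA_3$ and commute with $\Omega_3$. We may therefore take $w\in\cA_3$ of total angular momentum $\ell$. The coefficient $\xi$ of $1/|x|$ in $w$ is then a harmonic of degree $\ell$. Form $g$ with $s=1$, and put $\phi=w-g$. The singularities cancel, so $\phi\in H^2(S^5)$, and \eqref{eq:regular} gives $P_{12}\phi|_{x=0}=M\xi$. Green's formula at the three collision sets yields
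\[
\ip w{(\Omega_3-1)w}=\ip\phi{(3-\nabla^2_{S^5})\phi}+12\pi\int_{S^2}\ip\xi{M\xi}\,d\hat y.
\]
It remains to show that $M\ge0$. For $\ell=0$, we have $u=\cos\alpha$ and $M=-2\sX/\sqrt3\ge0$.

For $\ell\ge1$, the equation gives $u''\ge u$ wherever $u>0$. Starting from $\pi/2$, the solution is thus positive, decreasing, and convex on $[0,\pi/2)$. Convexity gives $u(\pi/3)\le1/3$. The function $u'^2-u^2$ is nonincreasing and vanishes at $\pi/2$, so $-u'(0)\ge1$. Therefore $M\ge1-4/(3\sqrt3)>0$.
\end{proof}

Consider three fermionic fields, and let $e$ be the unit totally antisymmetric tensor. It is fixed by $c$, so $c+c^{-1}\ge3|e\rangle\langle e|-1$. Moreover, $\|P_{12}e\|^2=\frac13\rank P$. If $\rank P\ge2$, then $\sX$ has an eigenvalue at least $\rank P-1\ge1>3\sqrt3/(2\pi)$. This contradicts Lemma~\ref{lem:contact}. For $n\le2$ we have $\dim V_-\le1$, so the fermionic statement in Theorem~\ref{thm:main}(iii) follows.

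\subsection{Bosons are excluded at large charge}
The six-point function does not exclude all bosonic solutions. For example, projection onto the $O(n)$ singlet gives $\sX=2/n$, which is below the threshold of Lemma~\ref{lem:three} for $n\ge3$. Positivity fails instead at large charge.

\begin{proposition}\label{prop:bosons}
For bosons and any projection $P\ne0$, the operator $S_N$ fails to be nonnegative for all sufficiently large $N$.
\end{proposition}

The mechanism is the familiar collapse of an attractive condensate. Appendix~\ref{app:bosons} gives a trial state in the contact domain. Together with Lemma~\ref{lem:contact}, this completes part (iii).

\section{Uniqueness of the unitary Fermi gas}\label{sec:unique}
In this section the fields are fermionic and $P=|\omega\rangle\langle\omega|$. Adding an unused component if $n$ is odd, we can choose an orthonormal basis $e_i,f_i$ in which
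\begin{equation}\label{eq:omega}
\omega=\frac1{\sqrt2}\sum_iw_i\,(e_i\otimes f_i-f_i\otimes e_i),\qquad w_i\ge0,\quad\sum_iw_i^2=1.
\end{equation}
We use this basis only for lower bounds, which restrict to the original components. We call the $e_i$ spin up and the $f_i$ spin down. The matrix $\sX=-2P_{12}(23)P_{12}$ equals $-w_i^2$ on $\omega\otimes e_i$ and $\omega\otimes f_i$. Lemma~\ref{lem:three} therefore gives $\Omega_3\ge1$. We now prove the same inequality at all higher charges.

\subsection{A lower bound on scaling dimensions}
Following Lieb \cite{Lieb}, we regard a state as a matrix between spin-down and spin-up states. We compare its evolution with that of a paired state.

\begin{lemma}\label{lem:pairing}
Let $\sh$ be a real symmetric matrix on $\C^L$, with second quantization $\widehat\sh$. For each $z$, let $g_{z,1},\dots,g_{z,k}\in\R^L$, with $\int\sum_i|g_{z,i}|^4dz<\infty$. Put
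\[
\sH=\widehat\sh_\uparrow+\widehat\sh_\downarrow-\int b_z^*b_z\,dz,\qquad
b_z^*=\sum_ia_\uparrow^*(g_{z,i})\,a_\downarrow^*(g_{z,i}).
\]
If $\sH\ge E$ on states with one fermion of each spin, then $\sH\ge NE/2$ on all $N$-fermion states.
\end{lemma}
\begin{proof}
Identify states with operators $W$ on the exterior algebra $\Lambda\C^L$. A state with $m$ up and $m'$ down particles maps $\Lambda^{m'}$ to $\Lambda^m$. Suppressing the label $z$, we have
\[
\sH W=\widehat\sh W+W\widehat\sh-\int\sum_{i,j}L_{ij}WL_{ij}^*\,dz,\qquad L_{ij}=a^*(g_i)a(g_j).
\]
By the Trotter formula, $T_t=e^{-t\sH}$ is completely positive. Let $1_m$ be the projection onto $\Lambda^m$, and put $A(t)=T_t1_1\ge0$. Then $\|A(t)\|\le\sqrt L\,e^{-tE}$, and
\[
\dot A=-\sh A-A\sh+\int\sum_{i,j}\ip{g_j}{Ag_j}\,|g_i\rangle\langle g_i|\,dz.
\]

Let $\Gamma(A)=\bigoplus_mA^{\wedge m}$. Its derivative in the direction $|u\rangle\langle v|$ is $a^*(u)\Gamma(A)a(v)$. The anticommutation relations and $\Gamma(A)a^*(g)=a^*(Ag)\Gamma(A)$ give
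\[
a(g)\Gamma(A)a^*(g)=\ip g{Ag}\,\Gamma(A)-a^*(Ag)\Gamma(A)a(Ag).
\]
Combining these identities, we find
\begin{equation}
(\partial_t+\sH)\Gamma(A(t))=\int\sum_{i,j}a^*(g_i)a^*(Ag_j)\,\Gamma(A)\,a(Ag_j)a(g_i)\,dz\ \ge0.
\end{equation}
Duhamel's formula now gives $T_t1\le\Gamma(A(t))$, and hence $\|T_t1_m\|\le\|A(t)\|^m$.

Let $W:\Lambda^{m'}\to\Lambda^m$ be an eigenvector of $\sH$ with eigenvalue $E'$ and operator norm one. The block matrix $\bigl(\begin{smallmatrix}1_m&W\\W^*&1_{m'}\end{smallmatrix}\bigr)$ is positive, and stays positive when $T_t$ is applied to its entries. Thus
\[
e^{-2tE'}=\|T_tW\|^2\le\|T_t1_m\|\,\|T_t1_{m'}\|\le\bigl(\sqrt L\,e^{-tE}\bigr)^{m+m'}.
\]
Letting $t\to\infty$ gives $E'\ge(m+m')E/2$.
\end{proof}

To apply the lemma, we smooth the contact interaction. Fix a nonnegative radial $g\in C_c^\infty(\R^3)$ of integral one. Put $g_\eps=\eps^{-3}g(\cdot/\eps)$ and $\gamma=g_\eps*g_\eps$, and define
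\begin{equation}\label{eq:regularized}
\begin{gathered}
(Bu)(z)=\iint g_\eps(x-z)g_\eps(y-z)u(x,y)\,dx\,dy,\qquad
\frac1\lambda=\iint\frac{\gamma(x)\gamma(y)}{4\pi|x-y|}\,dx\,dy,\\
H^\eps=-\frac12\nabla^2-\lambda\sum_pP_pB_p^*B_p.
\end{gathered}
\end{equation}
Let $C_\eps$ be convolution with $g_\eps$ in every position. Appendix~\ref{app:regularization} proves the following.

\begin{lemma}\label{lem:regularization}
(a) For $\psi\in\cD_N$, $H^\eps C_\eps\psi\to S_N\psi$ in $L^2$ as $\eps\to0$.

(b) For $0<E<2$ and sufficiently small $\eps$, $H^\eps+\frac12|\bx|^2\ge E$ on $\cF_2$.
\end{lemma}

By (a), $S_N$ is symmetric. Compress $H^\eps+\frac12|\bx|^2$ to the states built from finitely many real Hermite functions. By \eqref{eq:omega}, the result has the form in Lemma~\ref{lem:pairing}, with $g_{z,i}$ the projection of $\lambda^{1/4}w_i^{1/2}g_\eps(\cdot-z)\otimes e_i$. Compression preserves the bound (b). The interaction is bounded, so finite Hermite sums form a core. Hence $H^\eps+\frac12|\bx|^2\ge NE/2$ on $\cF_N$. Evaluate this on $C_\eps\psi$, let $\eps\to0$, and then let $E\to2$. We obtain
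\begin{equation}\label{eq:trap}
\boxed{S_N+\tfrac12|\bx|^2\ge N\quad\text{on }\cD_N.}
\end{equation}

Suppose that a unit vector $w\in\cA_N$ satisfies $\ip w{\Omega_Nw}\le s^2$ with $s>0$. In \eqref{eq:radial}, take the oscillator ground state in $R$ and the radial function $\rho^{s+1/2}e^{-\rho^2/2}$, approximated by compactly supported functions. The trapped energy is at most $5/2+s$. Thus \eqref{eq:trap} implies $\Omega_N\ge(N-5/2)^2$ for $N\ge3$. Together with the three-body bound, this gives
\begin{equation}\label{eq:casimir}
\Omega_N\ge1\qquad\text{for all }N\ge3.
\end{equation}

\subsection{Induction on the charge}
Every point of the hyperangular sphere splits into smaller clusters. Lower charges therefore determine $\Omega_N$, and \eqref{eq:casimir} leaves no choice at $\rho=0$.

\begin{proposition}\label{prop:esa}
For every $N$, the operator $S_N$ is essentially self-adjoint on $\cD_N$.
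\end{proposition}
\begin{proof}
This is known for $N=1,2$. Let $N\ge3$, and assume it for all smaller charges. We first show that $(\Omega_N+\mu)\cA_N$ is dense for large $\mu$.

Let $w$ be orthogonal to this range, and put $U=\rho^{-(3N-5)/2}w$, independent of $R$. The function $\rho^{1/2}$ is annihilated by $-\partial_\rho^2-1/(4\rho^2)$. Integration by parts in $R$ and $\rho$ therefore gives
\begin{equation}\label{eq:weak}
\ip U{(S_N+\tfrac\mu2\rho^{-2})\psi}=0,\qquad\psi\in\cD_N.
\end{equation}

Fix a configuration with $R=0$ and $\rho=1$, and group the particles whose positions coincide. The clusters have sizes $N_c<N$ and distinct positions $z_c$. In terms of their centers $R_c$ and hyperradii $\rho_c$, let
\[
\chi=\prod_c\eta(R_c-z_c)\,\eta(\rho_c).
\]
Choose the support of $\eta$ so small that, on $\operatorname{supp}\chi$, the clusters lie in disjoint balls and $\frac12\le\rho\le2$. By induction, $T=\sum_cS_{N_c}$ is essentially self-adjoint on the algebraic tensor product $\cD=\bigotimes_c\cD_{N_c}$.

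For $\psi\in\cD$, we claim that
\begin{equation}\label{eq:commutator}
\|[T,\chi]\psi\|^2\le C\ip\psi{(T+1)\psi}.
\end{equation}
The only derivatives in the commutator are $\nabla_{R_c}$ and $\eta'(\rho_c)\partial_{\rho_c}$, and $\eta'$ vanishes near zero. By \eqref{eq:radial}, $S_{N_c}$ is nonnegative and its form controls these derivatives whenever $\Omega_{N_c}\ge1/4$. For $N_c\ge3$, this condition follows from \eqref{eq:casimir}. For $N_c=2$, we have $\Omega_2=-\nabla^2_{S^2}+1/4$, and the boundary term at $\rho_c=0$ vanishes by the contact conditions. For $N_c=1$ there is no radial derivative. This proves \eqref{eq:commutator}.

Let $v$ be $\frac12\rho^{-2}$ truncated to the interval $[\frac18,2]$. For $\psi\in\cD$, the antisymmetrization of $\chi\psi$ lies in $\cD_N$. Since $U$ is antisymmetric, \eqref{eq:weak} gives
\[
\ip{\chi U}{(T+\mu v)\psi}=-\ip U{[T,\chi]\psi}.
\]
For $\mu\ge8$, we have $T+\mu v\ge T+1$ and $T+\mu v\ge\mu/8$. By \eqref{eq:commutator}, the right side is thus bounded in modulus by $C\mu^{-1/2}\|w\|\,\|(T+\mu v)\psi\|$. The range $(T+\mu v)\cD$ is dense in $\bigotimes_c\cF_{N_c}$, which contains $\chi U$. Hence
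\[
\|\chi U\|\le C\mu^{-1/2}\|w\|,
\]
with $C$ independent of $\mu$ and $w$. The interiors of finitely many sets $\{\chi=1\}$ cover a neighborhood of the compact sphere $\{R=0,\rho=1\}$. Summing over them gives $\|w\|\le C'\mu^{-1/2}\|w\|$, so $w=0$ for large $\mu$.

Thus $\Omega_N$ is essentially self-adjoint. Apply the spectral theorem to its closure. By \eqref{eq:radial} and \eqref{eq:casimir}, the relative part of $S_N$ becomes a direct integral of the operators $\frac12h_s$ with $s\ge1$. Each is essentially self-adjoint on $C_c^\infty(0,\infty)$, because $s^2-\frac14\ge\frac34$ \cite[Theorem~X.10]{RS}. Consequently $S_N$ is essentially self-adjoint already on the span of the products $u(R)v(\rho)w$ with $w\in\cA_N$.
\end{proof}

Lemma~\ref{lem:contact}, Proposition~\ref{prop:esa}, and \eqref{eq:intertwine} show that any solution with weight $P$ has $K_N(t)=e^{-tH_N}$, where $H_N=\overline{S_N}$. For $N\ge3$, this is the block decomposition
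\begin{equation}\label{eq:allblocks}
K_N(t)=e^{t\nabla_R^2/2N}\otimes e^{-th_s/2}\Big|_{s=\overline\Omega_N^{1/2}}.
\end{equation}
The exchanged dimensions are $\Delta=5/2+s\ge N$. For $N=1,2$ the lowest dimensions are $3/2$ and $2$.

\subsection{The gas satisfies the assumptions}
Take $\cF_N$ as the Hilbert space, with $J=1$ and $H=H_N$. The domain $\cD_N$ is invariant under translations, boosts, and dilatations, and $H_N\ge0$ by \eqref{eq:radial} and \eqref{eq:casimir}. Thus (A1)--(A3) hold.

For (A4), let $f\in\Dom H_N$ and $g\in\Dom H_M$ be localized in disjoint compact sets. The Hamiltonians act as differential operators away from collisions, so $H_Nf$ and $H_Mg$ are localized in the same sets. Choose smooth cutoffs $\theta_1,\theta_2$ with disjoint supports, equal to one near these sets. For $\psi\in\cD_{N+M}$, the function
\[
\psi\prod_{i\le N}\theta_1(x_i)\prod_{i>N}\theta_2(x_i)
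\]
belongs to $\cD_N$ in the first group of variables and to $\cD_M$ in the second, for almost every value of the other group. Fubini's theorem gives
\[
\ip{S_{N+M}\psi}{f\cdot g}=\ip\psi{H_Nf\cdot g+f\cdot H_Mg}.
\]
Since $S_{N+M}^*=H_{N+M}$, the product $f\cdot g$ lies in the domain and obeys the Leibniz rule. The two sides of \eqref{eq:gap} therefore agree through order $t^2$. This completes the proof of Theorem~\ref{thm:main}.

\section{Nonnegativity determines stochastic responses}\label{sec:stochastic}
For a reaction--diffusion process with $n$ species and no particle creation, the vacuum response $K_N(t)$ propagates the histories in which $N$ injected particles all survive. It acts on symmetric integrable functions of their positions and species. It need not be self-adjoint, so we replace (A1)--(A4) by the following assumptions.
\begin{enumerate}
\item[(B1)] Each $K_N(t)$ is a strongly continuous semigroup of contractions on $L^1$ that preserves nonnegativity, and $K_1(t)=e^{t\nabla^2/2}$.
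\item[(B2)] For $f,g$ localized in disjoint compact sets, $\|K(t)(f\cdot g)-K(t)f\cdot K(t)g\|_1=o(t)$.
\item[(B3)] For $d=1$, the four-point response has the Schr\"odinger-covariant form
\[
K_2=\frac1{2\pi t}\,e^{-(4R^2+r^2+s^2)/4t}\,F\Bigl(\frac{rs}{2t}\Bigr).
\]
Here $s,r>0$ are the initial and final separations, and $R$ is the displacement of the center. The function $F$ is a continuous matrix indexed by the species of the left and right particles.
\end{enumerate}

\begin{theorem}\label{thm:stochastic}
For $d\ge2$, (B1) and (B2) imply that all responses are free. For $d=1$, (B1)--(B3) imply
\begin{equation}\label{eq:idempotent}
\boxed{F(Z)=e^Z+(2Q-1)e^{-Z},\qquad Q^2=Q,\qquad Q_{ab}\ge0,\qquad\sum_aQ_{ab}\le1,}
\end{equation}
and $Q$ determines $K_N$ for every $N$.
\end{theorem}
\begin{proof}
By (B2), the generator obeys the Leibniz rule on disjointly localized elements of its domain. It therefore equals $\frac12\nabla^2$ on separated test functions. For $d\ge2$, these form a core for the Laplacian in $L^1$ by \eqref{eq:cutoff}, which proves the first statement.

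Let $d=1$. The kernel of $K_2$ obeys the heat equation in the initial variables, and substitution of (B3) gives $F''=F$. Strong continuity fixes the coefficient of $e^Z$ to be one. This gives the form of $F$, which is \eqref{eq:four} with $Q$ in place of $P$. Nonnegativity as $Z\to0$ gives $Q_{ab}\ge0$. The survival probability tends to $\sum_aQ_{ab}$ as $s\to0$, so this sum is at most one. The semigroup property and \eqref{eq:defect} give $Q^2=Q$. In particular, the generator equals $\frac12\nabla^2$ on pair functions $f$ for which $Qf$ extends to a test function even in $r$, and $(1-Q)f$ to one odd in $r$.

Let $\mathcal E_N$ be the span of the products of disjointly localized pair functions of this kind and one-particle test functions. The generator equals $\frac12\nabla^2$ on $\mathcal E_N$, and this space depends only on $Q$. It suffices to show that $(1-\frac12\nabla^2)\mathcal E_N$ is dense in $L^1$, since $\mathcal E_N$ is then a core.

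Let $u\in L^\infty$ annihilate this range. Regard $u$ as a vector-valued function on the chamber $x_1<\dots<x_N$. Consider a point of the closed chamber that is not a triple collision, with set $\cC$ of coincident pairs. Near it, write
\[
u=\sum_{A\subset\cC}u_A,\qquad u_A=E_A^{\mathsf T}u,\qquad
E_A=\prod_{p\in A}Q_p\prod_{p\in\cC\setminus A}(1-Q_p).
\]
Extend $u_A$ evenly in $r_p$ for $p\in A$, and oddly for the other pairs of $\cC$. We may test against $E_A\varphi$, where $\varphi$ has these parities and small support, by approximating $\varphi$ with sums of products. This shows that $\frac12\nabla^2u_A=u_A$ in a full neighborhood. Each $u_A$ is therefore smooth, and only $u_\cC$ can be nonzero at the given point.

Put $m=\max_a|u_a|$, extended symmetrically to $\R^N$. It is continuous away from triple collisions. By \eqref{eq:idempotent}, $Q^{\mathsf T}$ is a contraction in the maximum norm, so every component of $u_\cC$ is bounded in modulus by $m$. At the given point, one component of $u_\cC$ or $-u_\cC$ equals $m$. Thus $m$ is touched from below at each point by a solution of $\frac12\nabla^2v=v$. It inherits the local sub-mean-value inequality for this equation, so $(1-\frac12\nabla^2)m\le0$ as a distribution away from triple collisions.

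Triple collisions have codimension two and $m$ is bounded, so \eqref{eq:cutoff} extends the inequality to $\R^N$. Convolution with the positive Green function of $1-\frac12\nabla^2$ gives $m\le0$. Hence $u=0$.
\end{proof}

The pair conditions in \eqref{eq:idempotent} are of the type known for Brownian motion on metric graphs \cite{KPS}. For $A+B\to\emptyset$, the matrix $Q$ projects onto the pairs $AA$ and $BB$. Averaging over species gives the dimensions $\Delta=1,2$ with weights $\frac12,\frac12$, in agreement with Ref.~\cite{Shimada}. The bootstrap argument there takes the Casimir eigenvalue as input. Theorem~\ref{thm:stochastic} shows that every one-dimensional process satisfying (B1)--(B3) has this eigenvalue.

\section{Discussion and outlook}\label{sec:discussion}
\subsection{Main results}
Positivity and a neutral-channel gap reduce the bootstrap of fundamental fields in $d\ge2$ to three dimensions. There, among pure solutions with any number of bosonic fields or at most three fermionic fields, the unitary Fermi gas is the only interacting one. Its four-point function determines all its higher ordered correlators. For more fermionic fields, the pure solutions with one primary of dimension two are labeled by the numbers $w_i$ in \eqref{eq:omega}. Equal values give the $Sp(2k)$ gases used in large-$k$ expansions \cite{NikolicSachdev}.

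Special conformal invariance was not assumed in Theorem~\ref{thm:main}. It holds for the free solutions and, by \eqref{eq:four} and \eqref{eq:allblocks}, for the gases. Within this class, Galilean and scale invariance thus imply Schr\"odinger invariance, an implication that is not known in general \cite{Nakayama}.

\subsection{Cases that remain open}
We have not classified fermionic solutions with $n\ge4$ and $\rank P\ge2$. Lemma~\ref{lem:three} gives a necessary condition for them. For impure solutions we have determined only the four-point function. Their charge-two sector contains states outside $J\cF_2$, and further constraints would require crossing for the operators that create those states. In Theorem~\ref{thm:stochastic} we proved uniqueness for each $Q$, but did not construct a many-particle process for every $Q$.

Unequal masses, mixed statistics, and anyons lie outside our assumptions. Unequal masses can bring additional few-body data \cite{NST,CDFMT}, as can quantum theories in one dimension \cite{NT}. For long-range theories, \eqref{eq:hankel} describes the four-point constraints in each partial wave. It would be interesting to learn which of its solutions extend to all charges.

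\appendix
\section{The regularized pair interaction}\label{app:regularization}
We prove Lemma~\ref{lem:regularization}. By scaling, $\lambda$ is proportional to $\eps$. The operator $BB^*$ is convolution with $\gamma^2$, so $\|B\|=O(\eps^{-3/2})$.

\subsection{Convergence on the contact domain}
For $\psi\in\cD_N$, put $\xi_p=4\pi\lim_{r_p\to0}|r_p|\psi$. As a distribution,
\[
-\tfrac12\nabla^2\psi=S_N\psi+\sum_p\delta(r_p)\,\xi_p.
\]
Write $C_\eps=C_pC_p'$, where $C_p$ convolves the two positions in $p$ and $C_p'$ convolves the others. Since $C_p[\delta(r_p)\xi_p]=B_p^*\xi_p$, we have
\begin{equation}\label{eq:error}
H^\eps C_\eps\psi-C_\eps S_N\psi=\sum_pC_p'B_p^*\bigl(\xi_p-\lambda B_pC_pP_p\psi\bigr).
\end{equation}

Near $r_p=0$, the form \eqref{eq:local} reads $P_p\psi=\varphi_0+\varphi_1/|r_p|$, with $\varphi_0=0$ and $\varphi_1=\xi_p/4\pi$ at contact. Both functions are smooth in the positions of the pair. Their derivatives in these positions are bounded by a constant times a product of factors $1/|r_q|$ for other disjoint pairs $q$, which is locally square integrable. Finitely many such neighborhoods cover the relevant compact set. Now expand
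\[
(B_pC_pP_p\psi)(z)=\iint\gamma(x)\gamma(y)\,(P_p\psi)(z+x,z+y)\,dx\,dy
\]
by applying Taylor's theorem to $\varphi_0$ and $\varphi_1$ at $(z,z)$. The constant terms give $\xi_p/\lambda$. The linear terms vanish under $(x,y)\mapsto(-x,-y)$. The remainder is $O(\eps)$ in $L^2$. Each bracket in \eqref{eq:error} is therefore $O(\eps^2)$, and the right side is $O(\eps^{1/2})$. This proves (a).

\subsection{The two-body energy in the trap}
Let $\sh=-\frac12\nabla^2+\frac12x^2$ and $\sh_2=\sh\otimes1+1\otimes\sh\ge3$. It suffices to show that $\sh_2-E\ge\lambda B^*B$. Equivalently, we need
\[
\|B(\sh_2-E)^{-1}B^*\|\le\lambda^{-1}.
\]
The operator on the left is $\int_0^\infty e^{tE}m_t\,dt$, where $m_t$ has the nonnegative kernel
\[
m_t(z,z')=\ip{g_\eps(\cdot-z)}{e^{-t\sh}g_\eps(\cdot-z')}^2.
\]
We bound $\|m_t\|$ in two ways.

First, the kernel of $e^{-t\sh}$ is bounded by the free heat kernel $k_t$, so
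\[
\|m_t\|\le c_\eps(t):=\ip\gamma{k_{2t}*\gamma}\le(4\pi t)^{-3/2}.
\]
Here $\int_0^\infty c_\eps\,dt=\lambda^{-1}$, and $c_\eps(t)\to(4\pi t)^{-3/2}$ as $\eps\to0$.

Second, Jensen's inequality bounds $m_t$ by an average of translates of the squared Mehler kernel. That square is $(4\pi\sinh t)^{-3/2}$ times the Mehler kernel for mass two, whose norm is $e^{-3t/2}$. Thus $\|m_t\|\le e^{-3t/2}(4\pi\sinh t)^{-3/2}$.

Use the first bound for $t<\delta$ and the second for $t>\delta$. Letting $\eps\to0$ and then $\delta\to0$ gives
\[
\limsup_{\eps\to0}\bigl(\|B(\sh_2-E)^{-1}B^*\|-\lambda^{-1}\bigr)
\le\frac1{(4\pi)^{3/2}}\int_0^\infty\Bigl[\frac{e^{(E-3/2)t}}{\sinh^{3/2}t}-\frac1{t^{3/2}}\Bigr]dt.
\]
The integral increases strictly with $E$. At $E=2$ its integrand is the derivative of $2t^{-1/2}-2e^{-t/2}(\sinh t)^{-1/2}$, which vanishes at both endpoints. The integral is therefore negative for $E<2$, proving (b).

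\section{A trial state for resonant bosons}\label{app:bosons}
We prove Proposition~\ref{prop:bosons}. The tensors $e\otimes e$ span $V_+$, so some unit vector $e$ has $\omega=P(e\otimes e)\ne0$. Let $\xi_p$ be the tensor with $\omega$ in the pair $p$ and $e$ in all other positions.

Put $\Phi=\pi^{-3N/4}e^{-|\bx|^2/2}$, and let $\E$ denote expectation with density $\Phi^2$. For distinct pairs $p,q$, the joint density of $(r_p,r_q)$ is bounded independently of $N$. Away from collisions, $A=S_N+\frac12|\bx|^2$ satisfies
\[
\Phi^{-1}A\Phi=L+\tfrac32N,\qquad L=-\tfrac12\nabla^2+\bx\cdot\nabla.
\]
Take $0\le\eta\le1$ supported in the unit ball. For $0<\eps<\delta<1$, set
\[
j_p=\frac{\eta(r_p/\delta)}{|r_p|},\qquad
\Theta_p=\prod_{q\ne p}\bigl[1-\eta(r_q/\eps)\bigr],\qquad
f_p=j_p\Theta_p,\qquad\psi=\Phi\sum_p\xi_pf_p.
\]
The function $\Theta_p$ is even in $r_p$. Hence $\psi$ belongs to $\cD_N$ after a cutoff at large $|\bx|$, which can be removed in the graph norm of $A$.

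Suppose that $S_N\ge0$. The function $\Phi e^{\otimes N}$ is a limit of separated test functions in the oscillator form norm, and has energy $3N/2$. The Cauchy--Schwarz inequality for the form of $A$ gives
\begin{equation}\label{eq:cs}
|\omega|^4\Bigl|\sum_pb_p\Bigr|^2\le\frac{3N}2\sum_{p,q}|a_{pq}|,
\end{equation}
where $b_p=\E[(L+\frac32N)f_p]$ and $a_{pq}=\E[f_p(L+\frac32N)f_q]$. We let $\eps\to0$ at fixed $N$ and $\delta$. Constants in the terms that survive are independent of $N$ and $\delta$. We use
\[
\int j=O(\delta^2),\qquad\int j^2+\int|\nabla j|=O(\delta),\qquad
|\nabla\Theta_p|\le\frac C\eps\sum_{m\ne p}\mathbf1_{|r_m|<\eps}.
\]
In particular, $\E[j_p^2|\nabla\Theta_p|^2]\to0$.

\emph{The linear term.} As a distribution, $Lf_p$ has the additional term $4\pi\Theta_p$ times the Dirac mass at $r_p=0$, and its total expectation is zero. The density of $r_p$ at zero is $(2\pi)^{-3/2}$. Therefore
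\[
\lim_{\eps\to0}b_p=-4\pi(2\pi)^{-3/2}+O(N\delta^2).
\]

\emph{The diagonal terms.} Integration by parts gives
\[
\E[f_pLf_p]=\E[\Theta_p^2\,j_pLj_p]+\tfrac12\E[j_p^2|\nabla\Theta_p|^2].
\]
There is no boundary term, since $\Theta_p$ is even in $r_p$. As $|j_pLj_p|\le C\delta^{-2}|r_p|^{-2}\mathbf1_{|r_p|<\delta}$, we obtain $\limsup|a_{pp}|\le C(\delta^{-1}+N\delta)$.

\emph{The off-diagonal terms.} For $p\ne q$, the supports of $f_p$ and $f_q$ intersect away from all collisions. Hence $\E[f_pLf_q]=\frac12\E[\nabla f_p\cdot\nabla f_q]$. In this product, the term with $\nabla j_p\cdot\nabla j_q$ is $O(\delta^2)$. The term with $\nabla\Theta_p\cdot\nabla\Theta_q$ tends to zero by Cauchy--Schwarz. Each of the two mixed terms is bounded, up to exchanging $p$ and $q$, by
\[
\frac C\eps\sum_{m\ne q}\E\bigl[j_q\,|\nabla j_p|\,\mathbf1_{|r_m|<\eps}\bigr].
\]
The contribution of $m=p$ is $O(\delta^2)$, because $\int_{|r|<\eps}|\nabla j|=O(\eps)$. The contribution of any other $m$ is at most
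\[
\frac C\eps\,\E\bigl[|\nabla j_p|\,j_q^2\bigr]^{1/2}\,
\E\bigl[|\nabla j_p|\,\mathbf1_{|r_m|<\eps}\bigr]^{1/2}=O(\eps^{1/2}).
\]
Thus $\limsup|a_{pq}|\le C(\delta^2+N\delta^4)$.

Finally, take $\delta=N^{-2/3}$. For large $N$, the left side of \eqref{eq:cs} is at least a positive constant times $N^4$. The right side is at most
\[
CN\bigl[N^2(\delta^{-1}+N\delta)+N^4(\delta^2+N\delta^4)\bigr]=O(N^{11/3}).
\]
This contradiction proves the proposition.

\end{document}
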